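\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\def\Z{\mathbb Z}
\def\E{\mathbf E}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\sP{\mathsf P}
\def\sJ{\mathsf J}
\def\eps{\varepsilon}
\def\hS{\widehat S}
\def\re{\operatorname{Re}}

\title{The golden mean and the Fibonacci dynamical exponents
in systems with several conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-dimensional lattice gases with several conserved
quantities and product stationary measures, at a strictly hyperbolic
equilibrium point. Nonlinear fluctuating hydrodynamics predicts that a
normal mode with wave number $k$ lives for a time $|k|^{-z}$, where $z$
is a ratio of consecutive Fibonacci numbers or the golden mean. The
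value of $z$ is given by a rule involving only the second derivatives
of the macroscopic flux.

We prove this rule whenever no mode is quadratically coupled to
itself. For two conservation laws this covers the whole \emph{golden
mean class}, with $z=(1+\sqrt5)/2$. With more conservation laws all the
exponents $2,\frac32,\frac53,\frac85,\dots$ occur. The jump rates are
fixed, and no solvability, attractiveness or spectral gap bound is
assumed. The proof iterates, across scales, the correction used by
Valk\'o to decouple waves of different speeds.
\end{abstract}

\section{Introduction}

Under Eulerian scaling, small perturbations of the equilibrium of a
conservative particle system split into waves which travel with the
characteristic speeds. These waves decay on a longer time scale: a wave
of length $n$ survives for a time $n^z$, and $z$ is called its dynamical
exponent. With one conserved quantity the typical values are $2$ and
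the Kardar--Parisi--Zhang (KPZ) value $\frac32$. For the asymmetric
simple exclusion process the latter was established in \cite{FS,BS}.

For several conserved quantities, nonlinear fluctuating hydrodynamics
\cite{vB,Sp} predicts a richer picture. Spohn and Stoltz \cite{SS} and
Popkov, Schmidt and Sch\"utz \cite{PSS} classified the two-component
systems. They found that if each mode is driven by the square of the
other one, but not by its own square, then both exponents should equal
the golden mean. Popkov, Schadschneider, Schmidt and Sch\"utz
\cite{PSSS} derived a rule for any number of components, which produces
all ratios of consecutive Fibonacci numbers. These predictions rest on
the mode-coupling approximation and on simulations.

Rigorous results are scarce. The exponent $\frac32$ of a mode driven by
a diffusive one, together with its scaling function, was obtained for
harmonic chains with conservative noise \cite{BGJ,JKO}, and for an
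anharmonicity which vanishes in the limit \cite{BGJS}. Stochastic Burgers
equations were derived from weakly asymmetric multi-component systems
in \cite{BFS,CGMO}. For a fixed nonlinearity there are bounds which do
not match \cite{BG}, and it is known for certain anharmonic chains that
fluctuations persist for times $n^\alpha$ with $\alpha<\frac65$
\cite{OX}. The last paper singles out the extension of the harmonic
results to nonlinear dynamics as a major open problem. To our knowledge,
neither the golden mean nor any of $\frac85,\frac{13}8,\dots$ has been
derived for a system with local dynamics.

Here we prove the rule of \cite{PSSS} for the lattice gases of T\'oth
and Valk\'o \cite{TV}, at every strictly hyperbolic point at which there
is no KPZ mode. We determine the exponents only. The predicted scaling
functions, and systems containing a KPZ mode, are not treated.

The starting point is Valk\'o's proof \cite{V} that small perturbations
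of a hyperbolic equilibrium follow decoupled equations. Guided by weakly
nonlinear geometric optics \cite{DM}, he adds to the local equilibrium
state a quadratic correction, in which the interaction of two waves is
divided by the difference of their speeds. We apply this correction to
any number of waves, and to the resolvent instead of the relative
entropy. The errors which it creates for long waves are governed by
much shorter waves, to which it can be applied again. Each round
improves the bounds on the exponents, and the upper and lower bounds
have the same limit.

Several other ideas are borrowed. Estimating a resolvent on functions of
growing degree, and extending their coefficients to coinciding sites,
goes back to \cite{LQSY}. Alternating upper and lower bounds were
iterated in \cite{Y,CET} to find logarithmic corrections in two
dimensions. Lemma \ref{l:symbol} is a version of the second order
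Boltzmann--Gibbs principle of \cite{GJ}. The weight (\ref{size}), which
includes the distance from resonance, is in the spirit of \cite{Bo}.

\section{Microscopic models}

\subsection{State space, conserved quantities, generator}

Let $\Omega$ be a finite set and let
$\zeta=(\zeta^1,\dots,\zeta^d):\Omega\to\Z^d$ be such that
$1,\zeta^1,\dots,\zeta^d$ are linearly independent. For
$\omega\in\Omega^\Z$ write $\zeta_x=\zeta(\omega_x)$. The pair
$(\omega_x,\omega_{x+1})$ jumps to $(\omega',\omega'')$ with rate
$r(\omega_x,\omega_{x+1};\omega',\omega'')$. The generator of these
jumps is $L_x$, and $L=\sum_xL_x$. We make three assumptions.

\begin{enumerate}[(A)]
\item Jumps of positive rate preserve $\zeta_x+\zeta_{x+1}$.
\item On every sufficiently long segment, any two configurations with
the same $\sum\zeta_x$ are connected by jumps of positive rate inside
the segment and their reversals.
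\item There are a strictly positive probability measure $\pi$ and a
function $\gamma$ on $\Omega$ such that
\[
\sum_{\omega_0',\omega_1'}\Big\{
\frac{\pi(\omega_0')\pi(\omega_1')}{\pi(\omega_0)\pi(\omega_1)}
r(\omega_0',\omega_1';\omega_0,\omega_1)
-r(\omega_0,\omega_1;\omega_0',\omega_1')\Big\}
=\gamma(\omega_0)-\gamma(\omega_1).
\]
\end{enumerate}
Condition (C) is the cyclic identity of \cite{TV,V} in another form.
Condition (B) is weaker than the spectral gap bound assumed in \cite{V}.

\subsection{Stationary measures, fluxes, normal modes}

For $v$ in the interior of the convex hull of $\zeta(\Omega)$, let
$\pi_v$ be the probability measure proportional to
$e^{\theta\cdot\zeta}\pi$ under which $\zeta$ has mean $v$. The product
measures $\pi_v^{\Z}$ are stationary, and $\E_v$ denotes their
expectations. We have $L\zeta_x=j_{x-1}-j_x$ with
\[
j_x=\sum_{\omega',\omega''}r(\omega_x,\omega_{x+1};\omega',\omega'')
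\big(\zeta(\omega'')-\zeta_{x+1}\big).
\]
The macroscopic flux is $\Phi(v)=\E_vj_0$. The rates of the adjoint
generator $L^*$ are given by the first term in (C). Its current $j^*$
therefore satisfies $\E_vj_0^*=-\Phi(v)$.

By the Onsager relation of \cite{TV} (Lemma 1 of \cite{V}, applied to
each pair of components), the matrix $\Phi'(v)\mathbf{Cov}_v(\zeta)$ is
symmetric. Fix an equilibrium point. After tilting $\pi$ and making an
affine change of $\zeta$, we may thus assume that this point is $v=0$
and that
\[
\pi_0=\pi,\qquad \mathbf{Cov}_0(\zeta)=\mathrm{Id},\qquad
\Phi'(0)=\mathrm{diag}(c_1,\dots,c_d).
\]
The components $\zeta^a$ are now the \emph{normal modes}. Define
\[
G^a_{bb'}=\partial_b\partial_{b'}\Phi^a(0),\qquad
I_a=\{b:\ G^a_{bb}\ne0\}.
\]
The process is started from $\pi^\Z$, and $\E$ is its expectation. The
correlation function of mode $a$ and its Fourier transform are
\[
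S_a(x,t)=\E\big[\zeta^a_x(t)\zeta^a_0(0)\big],\qquad
\hS_a(k,t)=\sum_xe^{ikx}S_a(x,t).
\]
Since the rates are bounded and local, $S_a$ decays exponentially in
$x$, locally uniformly in $t$. Hence $\hS_a$ is continuous. Moreover
$|\hS_a|\le1$ and $\hS_a(k,0)=\hS_a(0,t)=1$.

\subsection{Examples}\label{s:ex}

The following multi-lane exclusion processes are of the type introduced
in \cite{PS}. Let $\Omega=\{-1,1\}^\ell$ and let $W$ be a multilinear
polynomial in $\ell$ variables. The spins $\omega^i_x,\omega^i_{x+1}$
of lane $i$ are exchanged with rate
\[
r_0+\tfrac12(\omega^i_x-\omega^i_{x+1})
\int_0^1\partial_iW\big((1-s)\omega_x+s\omega_{x+1}\big)\,ds,
\]
where $r_0$ is so large that the rates are positive. The integral does
not depend on lane $i$. So (C) holds with uniform $\pi$ and
$\gamma=-W$. If the mean spins are $m_1,\dots,m_\ell$, the flux in lane
$i$ is $(1-m_i^2)\partial_iW(m)$.

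\emph{Two lanes.} Take $W=\beta\omega^1+\omega^1\omega^2$. At mean spins
$(0,m)$ the speeds are $c_\pm=\pm\sqrt{1-m^2}$, and
\[
G^+_{++}=G^-_{--}=-\frac{\beta+3m}{\sqrt2},\qquad
G^+_{--}=G^-_{++}=-\frac{\beta-m}{\sqrt2}.
\]
For $0<|\beta|<3$ and $m=-\beta/3$ we get $I_+=\{-\}$ and $I_-=\{+\}$.

\emph{Prescribed couplings.} Let sets $I_a\subset\{1,\dots,d\}\setminus
\{a\}$ be given. Take $d$ triples of lanes, and also exchange at rate
one the spins of a triple at the same site. Then the sums over the
triples are the conserved quantities. Their fluxes are
$(1-m_a^2)\partial_aU(m)$, where $U$ is $W$ with the three variables of
triple $a$ set equal to $m_a$. Every cubic polynomial $U$ arises in
this way. The choice
\[
U=\tfrac12\sum_aa\,m_a^2+\sum_a\sum_{b\in I_a}m_am_b^2
\]
gives distinct speeds and the prescribed sets $I_a$ at $m=0$.

\section{Decay of the normal modes}

We assume from now on that the equilibrium point is strictly hyperbolic
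and that there is no KPZ mode:
\begin{equation}\label{hyp}
c_a\ne c_b\quad\text{for }a\ne b,\qquad\qquad
G^a_{aa}=0\quad\text{for all }a.
\end{equation}

\subsection{Formal perturbation}

This subsection gives a heuristic reason for the definition
(\ref{rule}). To second order the Euler equations read
\[
\partial_tv^a+\partial_x\Big(c_av^a+
\tfrac12\sum_{b,b'}G^a_{bb'}v^bv^{b'}\Big)=0.
\]
Under (\ref{hyp}) the decoupled equations of \cite{V} are linear, so any
anomalous decay has to come from the terms which were corrected away
there. If $b\in I_a$, a wave of type $a$ and wave number $k$ is coupled
to pairs of waves of type $b$ with wave numbers $p$ and $k-p$. The
frequencies differ by $(c_a-c_b)k$. If such a pair decays at rate
$|p|^{z_b}$, second order perturbation theory gives the damping rate
\[
k^2\,\re\int\frac{dp}{i(c_a-c_b)k+|p|^{z_b}}\ \asymp\ |k|^{1+1/z_b}.
\]
Pairs of different types contribute only $k^2$. This leads to the rule
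of \cite{PSSS}:
\begin{equation}\label{rule}
z_a=2\quad\text{if }I_a=\emptyset,\qquad\qquad
z_a=\min_{b\in I_a}\Big(1+\frac1{z_b}\Big)\quad\text{otherwise}.
\end{equation}
The right-hand side is a contraction of $[\frac32,2]^d$, so (\ref{rule})
has a unique solution there. Starting from $a$ and passing repeatedly to
a minimizing $b$, we either reach a mode with $I_b=\emptyset$ or enter a
cycle. In the first case $z_a$ is one of
$2,\frac32,\frac53,\frac85,\dots$ In the second case
$z_a=(1+\sqrt5)/2$.

\subsection{The main result}

\begin{theorem*}
Assume (A)--(C) and (\ref{hyp}), and let $(z_a)$ solve (\ref{rule}).
For every $\eps>0$ there is a constant $C$ such that for all $a$, all
sufficiently small $k\ne0$ and all $t\ge0$
\begin{align}
1-\re\big(e^{-ic_akt}\,\hS_a(k,t)\big)&\le C\,t\,|k|^{z_a-\eps},
\label{main1}\\
\int_0^\infty|\hS_a(k,s)|^2\,ds&\le C\,|k|^{-z_a-\eps}.\label{main2}
\end{align}
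In particular, the lifetime of the mode satisfies
\[
\int_0^\infty|\hS_a(k,s)|^2\,ds=|k|^{-z_a+o(1)}\qquad(k\to0).
\]
\end{theorem*}

The same exponent governs the width of the correlation peak.

\begin{corollary*}
Under the assumptions of the Theorem, as $T\to\infty$,
\[
\frac1T\int_0^T\sum_x\big|x-\lfloor c_at\rfloor\big|\,S_a(x,t)\,dt
=T^{1/z_a+o(1)}.
\]
\end{corollary*}

\noindent\textbf{Remarks.}

\noindent 1. If $d=2$, $G^1_{11}=G^2_{22}=0$ and
$G^1_{22}G^2_{11}\ne0$, both exponents are the golden mean. This is the
case for the two-lane model of subsection \ref{s:ex}.

\noindent 2. The choice $I_1=\emptyset$, $I_a=\{a-1\}$ in the second
example gives a lattice gas whose exponents are the first $d$ terms of
$2,\frac32,\frac53,\frac85,\dots$

\noindent 3. Nothing is assumed about higher derivatives of $\Phi$.
Cubic terms are expected to produce logarithmic corrections for
diffusive modes, so the $o(1)$ should not be removable in general.

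\section{Proof}

We first reduce the problem to two inequalities for explicit operators
in Fourier space, (\ref{F1}) and (\ref{F2}). The exponents are extracted
from them in subsections \ref{s:corr} and \ref{s:iter}.

\subsection{The resolvent seminorm}

We work in the complex space $L^2(\pi^\Z)$, with
$\langle f,g\rangle=\E\bar fg$. Local functions are a core for $L$. The
Dirichlet form $\cE(F)=\re\langle F,-LF\rangle$ is half the expected sum
of the squared increments of $F$, weighted by the rates.

Fix a small $\kappa>0$, any $\lambda>0$, and a real $\xi$ with
\begin{equation}\label{xi}
|\xi|\le C_0\kappa,\qquad C_0=1+2\max_a|c_a|.
\end{equation}
Put $\|F\|_1^2=\lambda\|F\|^2+\cE(F)$, let $\|\cdot\|_{-1}$ be the dual
norm, and define
\[
\cN(h)=\re\langle h,(\lambda+i\xi-L)^{-1}h\rangle
=\|(\lambda+i\xi-L)^{-1}h\|_1^2 .
\]
Then $\cN^{1/2}$ is a seminorm, and
\begin{equation}\label{basic}
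\cN(h)\le\|h\|_{-1}^2,\qquad
\cN\big((\lambda+i\xi-L)F\big)=\|F\|_1^2 .
\end{equation}

A \emph{kernel} of degree $n\ge1$ is a square summable function
$g(x,a)$ of $x\in\Z^n$ and $a\in\{1,\dots,d\}^n$. We use the same letter
for its Fourier transform, $g(x,a)=\int e^{iq\cdot x}g(q,a)\,dq$. Wave
numbers are taken modulo $2\pi$ in $[-\pi,\pi]$, with normalized
Lebesgue measure, and integrals of $|g|^2$ include the sum over $a$. We
call $(a_j,q_j)$ the $j$th \emph{wave} and $a_j$ its \emph{type}. A
kernel is \emph{admissible} if it is supported in
\[
\kappa/2\le|q_1+\dots+q_n|\le2\kappa .
\]
We write $X\lesssim Y$ if $X\le C(\log\frac1\kappa)^CY$. All constants
may depend on the model, on the degrees and on the parameter $\eps$
below. They never depend on $\kappa,\lambda,\xi$ or on the kernels.

\subsection{Replacing non-conserved observables}

Complete $\chi_a=\zeta^a$, $a\le d$, to a real orthonormal basis
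$(\chi_\alpha)$ of the centered functions in $L^2(\Omega,\pi)$. For
distinct sites $x_1,\dots,x_n$ let
\[
M(x,\alpha)=\prod_j\chi_{\alpha_j}(\omega_{x_j}).
\]
Up to the order of the factors, these monomials and the constant $1$
form an orthonormal basis. This defines the degree of a function. A
\emph{generalized kernel} is a kernel in which all labels $\alpha$ are
allowed. A centered function of finite degree is admissible if its
coefficients are admissible generalized kernels. This is a condition on
its spectrum under the shifts $\tau_y$, so it is preserved by bounded
maps commuting with them.

A \emph{separation rule} assigns to each $x\in\Z^n$ an $n$-tuple
$\bar x$ of distinct sites, with $|\bar x-x|$ bounded. Fix one for each
$n$, the identity for $n=1$, and put
\[
\sJ g=\sum_{x,\alpha}g^{\rm sym}(x,\alpha)\,M(\bar x,\alpha),
\]
where $g^{\rm sym}$ is the average of $g$ over permutations of the
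waves. We extend $\sJ$ linearly to sums of kernels of different degrees.
A local function $e$ is \emph{null} if $\E_ve=0$ for every $v$.

\begin{lemma}\label{l:J}
(i) If $e$ is null and depends on the sites of a segment $\Lambda$, then
\[
\sum_y\sum_{x,\alpha}|\langle M(x,\alpha)\,\tau_ye,F\rangle|^2\le
C\,\cE(F),
\]
where $x$ runs over the $n$-tuples of distinct sites outside
$y+\Lambda$, for a fixed $n\ge0$.

(ii) For every separation rule and every generalized kernel $g$,
\[
\Big\|\sJ g-\sum g(x,\alpha)M(\bar x,\alpha)\Big\|_{-1}\le C\|g\|,
\qquad
\|\sJ g\|_{-1}^2\le C\int\frac{|g|^2}{\lambda+|q|^2}.
\]
\end{lemma}

\begin{proof}
(i) Exponentials are linearly independent, so a function on
$\Omega^\Lambda$ is null exactly when its conditional mean given
$\sum_\Lambda\zeta$ vanishes. By Bessel's inequality, the sum for a
fixed $y$ is therefore at most a constant times the expected variance of
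$F$ given $\sum_{y+\Lambda}\zeta$ and the spins outside $y+\Lambda$.
This quantity increases with $\Lambda$. For a long enough $\Lambda$ it
is bounded, by (B), by a constant times the Dirichlet form of the bonds
in $y+\Lambda$. Now sum over $y$.

(ii) Suppose $x'$ is obtained from $x$ by exchanging the contents of two
neighboring sites. Then $M(x,\alpha)-M(x',\alpha)$ is a translate of one
of finitely many null functions, times a monomial in other sites. Any
two tuples of distinct sites at bounded distance are joined by a bounded
number of such exchanges. Hence, by (i), for each fixed $C'$
\[
\sum_\alpha\sum_{|x-x'|\le C'}
|\langle M(x,\alpha)-M(x',\alpha),F\rangle|^2\le C\,\cE(F).
\]
The first bound follows, because $\sJ g$ is an average of sums formed
with different separation rules. We also see that
$\widetilde F(x,\alpha)=\langle M(\bar x,\alpha),F\rangle$ satisfies
$\lambda\|\widetilde F\|^2+\|\nabla\widetilde F\|^2\le C\|F\|_1^2$,
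where $\nabla$ is the discrete gradient on $\Z^n$. The second bound
follows by duality.
\end{proof}

For a finitely supported profile $v=(v_y)_{y\in\Z}$ let $\E_v$ be the
expectation under the local equilibrium measure $\prod_y\pi_{v_y}$. We
call $v\mapsto\E_vh$ the \emph{symbol} of $h$. Its Taylor term of degree
$m$ is $\sum h_m(x,a)\prod_jv_{x_j}^{a_j}$, with a unique symmetric
$h_m$.

\begin{lemma}\label{l:symbol}
If $h$ is admissible and has degree at most $n$, then
\[
\Big\|h-\sum_{m=1}^{n+1}\sJ h_m\Big\|_{-1}\lesssim\|h\|.
\]
\end{lemma}

\begin{proof}
We first show that for $\alpha>d$
\begin{equation}\label{subst}
\chi_\alpha(\omega_0)=\text{a null function}
+\text{a combination of monomials of degree}\ge2 .
\end{equation}
Consider the space of one-site functions
$\sum_y\E[e\mid\omega_y=\cdot\,]$, with $e$ null. Let $\chi$ be centered
and orthogonal to this space. Then for every $l$ the sum
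$\sum_{y=1}^l\chi(\omega_y)$ is orthogonal to all null functions, so it
is a function of $\sum_{y=1}^l\zeta_y$. Thus the numbers $\chi(\omega)$
satisfy all the integer linear relations satisfied by the vectors
$(1,\zeta(\omega))$. These span the real relations, since $\zeta$ is an
affine image of an integer valued function. Therefore $\chi$ is a
combination of the $\zeta^a$. It follows that our space contains
$\chi_\alpha$ for $\alpha>d$. The degree one part of the corresponding
$e$ differs from $\chi_\alpha(\omega_0)$ by a null function. This proves
(\ref{subst}).

Assign to a generalized kernel the symbol
$\sum g(x,\alpha)\prod_j\E_{v_{x_j}}\chi_{\alpha_j}$. The symbols of the
coefficients $g$ of $h$ add up to the symbol of $h$. By Lemma
\ref{l:J}(ii) we may replace $h$ by the sum of the functions $\sJ g$.

Suppose that a component of $g$ has a label $\alpha_j>d$. Pass to a
separation rule with large gaps, and substitute (\ref{subst}) for the
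$j$th factor. By Lemma \ref{l:J}(i) the null part has
$\|\cdot\|_{-1}$ norm at most $C\|g\|$. Up to an error of the same size,
the rest is a sum of terms $\sJ g'$. Here $g'$ is obtained from $g$ by
replacing the $j$th wave by at least two waves, all at the site $x_j$.
This substitution preserves admissibility and the total symbol, and
$\|g'\|\le C\|g\|$.

Repeat this until every term either has degree at least $n+2$ or has
only labels $\alpha\le d$. The Fourier transform of a term of the first
kind depends only on at most $n$ sums of wave numbers. This leaves
$l\ge2$ free variables, and $\int(\kappa^2+|p|^2)^{-1}d^lp\lesssim1$. By
Lemma \ref{l:J}(ii) such a term has $\|\cdot\|_{-1}$ norm
$\lesssim\|h\|$. Its symbol vanishes to order $n+2$. So the remaining
terms add up, after symmetrization, to $h_1,\dots,h_{n+1}$.
\end{proof}

\subsection{The generator on local equilibrium states}

Our test functions are the Taylor coefficients of the density
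$\psi_v=\prod_y\pi_{v_y}(\omega_y)/\pi(\omega_y)$:
\[
P(x,a)=\frac{\partial^n\psi_v}
{\partial v^{a_1}_{x_1}\cdots\partial v^{a_n}_{x_n}}\Big|_{v=0},
\qquad \sP g=\sum_{x,a}g(x,a)P(x,a).
\]
Each $P(x,a)$ is a product of centered one-site functions over the set
$\{x_1,\dots,x_n\}$. Two of them are orthogonal unless these sets agree,
so $\|\sP g\|\le C\|g\|$. In degree one
$\sP g=\sJ g=\sum g(x,a)\zeta^a_x$.

Define the \emph{frequency}
\[
\Xi(q,a)=\sum_jc_{a_j}q_j-\xi
\]
and the operator $A=i\Xi+A_++A_-$ on kernels, as follows.
\begin{itemize}
\item $A_+g$ is the sum of all \emph{splittings}. One wave $(a,k)$ is
replaced by two waves $(b,p),(b',k-p)$, and the kernel is multiplied by
$\frac i2kG^a_{bb'}$.
\item $A_-g$ is the sum of all \emph{mergers}. An unordered pair of
waves $(b,p),(b',k-p)$ is replaced by one wave $(a,k)$. The kernel is
multiplied by $ikG^a_{bb'}$ and integrated over $p$.
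\end{itemize}
The order of the resulting waves plays no role, since $\sJ$ symmetrizes.

\begin{lemma}\label{l:gen}
For every admissible kernel $g$,
\[
\cE(\sP g)+\|(L-i\xi)\sP g-\sJ Ag\|_{-1}^2\lesssim\int|q|^2|g|^2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: gradient bounds.} We claim that
\begin{equation}\label{grad}
\cE(\sP g)+\|L\sP g\|^2\le C\|\nabla g\|^2
\end{equation}
for all kernels. As $L$ is closed, we may take $g$ finitely supported
in $x$. We fix the types and drop them from the notation.

Consider a bond $\{y,y+1\}$. Group the terms of $\sP g$ according to
$T=\{j:x_j\in\{y,y+1\}\}$ and to the other positions $x_{T^c}$. Then
$P(x)=P(x_T)P(x_{T^c})$. The sum of $P(x_T)$ over $x_T\in\{y,y+1\}^T$ is
a derivative of $\pi_v(\omega_y)\pi_v(\omega_{y+1})/
\pi(\omega_y)\pi(\omega_{y+1})$. It depends only on
$\zeta_y+\zeta_{y+1}$, so jumps on this bond do not change it. In the
increments of $\sP g$ we may therefore replace $g(x)$ by
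$g(x)-g(x^y)$, where $x^y$ has all coordinates in $T$ equal to $y$. The
squares of these differences, summed over $x$ and $y$, are bounded by
$C\|\nabla g\|^2$. Orthogonality now gives the bound on $\cE(\sP g)$. It
also bounds the contribution to $L\sP g$ of the centered parts of the
functions $L_yP(x_T)$.

By (C), the mean of $L_yP(x_T)$ is
$\E[(\gamma(\omega_y)-\gamma(\omega_{y+1}))P(x_T)]$. It vanishes unless
the coordinates in $T$ coincide. The means thus give $P(x_{T^c})$ a
coefficient proportional to $\sum_y(g(x^{y+1})-g(x^y))$, where $y$ runs
over the bonds avoiding $x_{T^c}$. The sum over all $y$ is zero. So we
may sum over the at most $2n$ excluded bonds instead, and (\ref{grad})
follows.

For admissible $g$ we have $|\xi|\,\|g\|\le C\|\nabla g\|$, by
(\ref{xi}). The function $h=(L-i\xi)\sP g$ is admissible, has degree at
most $n+1$, and satisfies $\|h\|\le C\|\nabla g\|$. By Lemma
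\ref{l:symbol} it remains to compare $h_1+\dots+h_{n+2}$ with $Ag$.

\emph{Step 2: the symbol.} The function
$\sum_\omega\pi_v(\omega)\pi_{v'}(\omega)/\pi(\omega)$ is symmetric in
$v,v'$. At $v=0$ it equals $1$ and has gradient $v'$. Hence it equals
$\exp(v\cdot v'+\eta(v,v'))$, where every Taylor term of $\eta$ has
degree at least two both in $v$ and in $v'$. For small profiles $v,v'$
we get
\begin{align*}
\E_{v'}\psi_v&=\exp\sum_y\big(v_y\cdot v'_y+\eta(v_y,v_y')\big),\\
\E_{v'}L\psi_v&=\E_{v'}\psi_v\ \sum_yB(v_y,v_{y+1};v'_y,v'_{y+1}),
\end{align*}
where the $y$th summand in the second line is
$\E_{v'}L_y\psi_v/\E_{v'}\psi_v$. The symbols of $\sP g$ and $L\sP g$
are obtained by differentiating these formulas in $v$.

Call a part of $\sum\eta$ or $\sum B$ which is homogeneous of degree $m$
in $v$ and $l$ in $v'$ an $(m,l)$-\emph{vertex}. By the Leibniz rule,
each Taylor coefficient of the two symbols is a finite sum of terms of
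the following form. Some disjoint groups of waves of $g$ enter vertices.
The other waves are unchanged; this is the effect of
$\exp\sum v_y\cdot v'_y$. An $(m,l)$-vertex replaces wave numbers
$p=(p_1,\dots,p_m)$ by $p'=(p_1',\dots,p_l')$ with the same sum $k$. It
multiplies by a trigonometric polynomial $V(p,p')$, which depends on the
types and is symmetric in the incoming and in the outgoing waves, and it
integrates over $p$ at fixed $k$. The terms of $L\sP g$ contain exactly
one $B$-vertex, and those of $\sP g$ contain none.

By (A), $B=0$ when $v_y=v_{y+1}$. By stationarity, $\sum_yB=0$ when $v'$
is constant. Hence there are no $B$-vertices with $m=0$ or $l=0$. In
particular all the terms are bounded operators, and the description
extends from finitely supported $g$ to all kernels. For the other
$B$-vertices, $V$ vanishes when $p=0$ and when $p'=0$. Taylor's formula
in the coordinates $k,p_2,\dots,p_m,p_2',\dots,p_l'$ gives
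\begin{equation}\label{vertex}
V(p,p')=ikV_0+O(|p|\,|p'|),
\end{equation}
with a constant $V_0$. The parts of $\E_{v'}L\psi_v$ which are linear in
$v$, respectively in $v'$, are
\[
\sum_y(v_{y+1}-v_y)\cdot\E_{v'}j_y,\qquad
\sum_y(v'_{y+1}-v'_y)\cdot\E_{v}j^*_y .
\]
On constant profiles these two expectations equal $\Phi(v')$ and
$-\Phi(v)$. Therefore the leading terms $ikV_0$ of the $B$-vertices
$(1,1)$, $(1,2)$ and $(2,1)$ produce $i\sum c_{a_j}q_j$, $A_+$ and
$A_-$, respectively. The term of $-i\xi\sP g$ without vertices is
$-i\xi g$. Together they make up $Ag$.

\emph{Step 3: the other terms.} By Lemma \ref{l:J}(ii) it is enough to
show that the pairing of each remaining term with a kernel $F$ is
\[
\lesssim\Big(\int|q|^2|g|^2\Big)^{1/2}\Big(\int|q|^2|F|^2\Big)^{1/2}.
\]
For the remainders in (\ref{vertex}) this is the Schwarz inequality.

In the other terms, $g$ and $F$ share some variables: the unchanged wave
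numbers and the sums $k$ at the vertices. Let $s\ge\kappa/C$ be the
Euclidean norm of the shared variables. The multiplier contains a factor
$k$ or $\xi$, so it is at most $Cs$. In addition $g$ depends on
$\nu=\sum(m-1)$ variables and $F$ on $\nu'=\sum(l-1)$ variables, with
sums over the vertices. The Schwarz inequality in these variables gives
the required bound, multiplied by $\sup_s s\,(H_\nu H_{\nu'})^{1/2}$,
where
\[
H_\nu=\int\frac{d^\nu p}{s^2+|p|^2},\qquad
H_0=s^{-2},\quad H_1\le Cs^{-1},\quad H_\nu\lesssim1\ \ (\nu\ge2).
\]
This factor is $\lesssim1$ if $\nu+\nu'\ge2$. Every $\eta$-vertex has
$m,l\ge2$, so the terms with $\nu+\nu'\le1$ are exactly those collected
in $Ag$.
\end{proof}

From now on all kernels are admissible. We call $[g]=\cN(\sJ g)$ the
\emph{cost} of $g$. Lemmas \ref{l:J} and \ref{l:gen}, together with
(\ref{basic}) and $\|\lambda\sP g\|_{-1}^2\le\lambda\|\sP g\|^2$, give
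\begin{align}
[h]&\lesssim\int\frac{|h|^2}{\lambda+|q|^2},\label{F1}\\
[Ag]&\lesssim\int(\lambda+|q|^2)\,|g|^2.\label{F2}
\end{align}
Since $[\,\cdot\,]^{1/2}$ is a seminorm, we may cut a kernel into
$O(\log\frac1\kappa)$ pieces and estimate them separately.

\subsection{Correcting the non-resonant terms}\label{s:corr}

We start with two direct consequences of (\ref{F1}).

\begin{enumerate}[(a)]
\item Consider a splitting of a wave $(a,k)$ of $g$. The part where
$|k|\le s$ costs $\lesssim s\|g\|^2$. So does the part where $p$ lies in
a set of measure at most $s$, which may depend on the other variables.
Indeed, in both cases $\int k^2(k^2+p^2)^{-1}dp\le Cs$.
\item A merger costs $\lesssim s\|g\|^2$ if, for fixed outgoing wave
numbers, only a set of $p$ of measure at most $s$ contributes. This is
the Schwarz inequality in $p$; the factor $k^2$ is absorbed by the
denominator in (\ref{F1}).
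\end{enumerate}
In particular
\begin{equation}\label{crude}
[A_+g]+[A_-g]\lesssim s\|g\|^2\qquad\text{if }|q|\le s
\text{ on the support of }g.
\end{equation}

\begin{lemma}[Correction]\label{l:corr}
Suppose that $|\Xi|\ge\sigma>0$ on the support of $h$, and let
$g=h/(i\Xi)$. Then
\begin{equation}\label{corr}
[h]\lesssim\sigma^{-1}\|h\|^2+\int|q|^2|g|^2+[A_+g]+[A_-g].
\end{equation}
If also $|q|\le s$ on the support of $h$, then
\begin{equation}\label{corr1}
[h]\lesssim(\sigma^{-1}+s\sigma^{-2})\|h\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\lambda\ge\sigma$ use (\ref{F1}). Otherwise write
$h=Ag-A_+g-A_-g$ and use (\ref{F2}), noting that
$\lambda\|g\|^2\le\sigma^{-1}\|h\|^2$. The second bound follows from the
first and (\ref{crude}).
\end{proof}

To see the connection with \cite{V}, let $h$ be a splitting of a single
wave $(a,k)$ with zero frequency. Division by $\Xi$ turns the factor $k$
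into $1/(c_b-c_a)$ for a pair of type $b$, and into $k/((c_b-c_a)p)$ for
the pair $(b,p),(a,k-p)$. These are the Fourier multipliers of the
correction used there.

Define the \emph{size} of a family of waves as
\begin{equation}\label{size}
\varrho(q,a)=|\Xi(q,a)|+\sum_j|q_j|^{z_{a_j}}.
\end{equation}
Note that $\kappa^2/C\le\varrho\le C$ and $|q|^2\le C\varrho$. For
$0<\eps\le\frac12$ consider the following two statements, each about
kernels of all degrees:
\begin{align*}
\mathbf D(\eps):&\qquad
[h]\lesssim\int|h|^2\,\min_j|q_j|^{-z_{a_j}-\eps};\\
\mathbf S(\eps):&\qquad
[A_+g]\lesssim R^{1-\eps}\|g\|^2\quad\text{whenever }
\varrho\le R\text{ on the support of }g.
\end{align*}
The first says that waves decay at least as fast as predicted, up to
$\eps$. The second says that splittings do not make them decay faster.
Since $\frac32\le z_a\le2$, the statements $\mathbf D(\frac12)$ and
$\mathbf S(\frac12)$ follow from (\ref{F1}) and (\ref{crude}).

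The estimates below also follow from (\ref{F1}) and (\ref{crude}) when
the scale $R$ is bounded away from zero, so we take $R$ small. Then the
wave numbers are small and add as real numbers. The only exception is
the part $|p|>1$ of a splitting. By (\ref{F1}) it costs
$\lesssim\int|q|^2|g|^2\le CR\|g\|^2$, and we leave it out.

Put $\delta=\frac12\min_{a\ne b}|c_a-c_b|$. Given $R$, we call the part
of a merger with $b=b'$ and $|k|\le R/\delta$ \emph{slow}.

\begin{lemma}[Mergers]\label{l:merge}
Let $\varrho\le R$ on the support of $g$. The parts of $A_-g$ which are
not slow cost $\lesssim R\|g\|^2$. If $\mathbf D(\eps)$ holds, then
$[A_-g]\lesssim R^{1-\eps}\|g\|^2$.
\end{lemma}

\begin{proof}
Let $h$ be the merger of $(b,p),(b',k-p)$ into $(a,k)$. If $b\ne b'$,
the frequency before the merger is affine in $p$ with slope
$c_b-c_{b'}\ne0$. Its modulus is at most $R$, so (b) applies with
$s=CR$.

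Let $b=b'$. We may assume $b\in I_a$. Then $a\ne b$ by (\ref{hyp}), and
$z_a\le1+1/z_b$ by (\ref{rule}). Since $|p|\le R^{1/z_b}$,
\begin{equation}\label{mer}
\int k^{-2}|h|^2\le CR^{1/z_b}\|g\|^2 .
\end{equation}
The merger changes the frequency by $(c_a-c_b)k$. On a dyadic piece
$\sigma\le|k|\le2\sigma$ with $\sigma\ge R/\delta$, the new frequency
therefore satisfies $|\Xi|\ge\delta\sigma$. All wave numbers, and hence
$\sigma$, are at most $CR^{1/2}$. By (\ref{corr1}) and (\ref{mer}) this
piece costs $\lesssim R^{1/2+1/z_b}\|g\|^2\le R\|g\|^2$.

On the slow part use $\mathbf D(\eps)$ for the wave $(a,k)$ if
$z_a+\eps\le2$, and (\ref{F1}) otherwise. By (\ref{mer}) the cost is
$\lesssim R^{2-z_a-\eps+1/z_b}\|g\|^2\le R^{1-\eps}\|g\|^2$.
\end{proof}

\subsection{The iteration}\label{s:iter}

Let $0<\eps\le\frac12$ and $\eps'=\eps/(1+\eps)$. Then
$\eps/z_a\le\eps'$ for all $a$.

\begin{lemma}\label{l:S}
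$\mathbf D(\eps)$ and $\mathbf S(\eps)$ imply $\mathbf S(\eps')$.
\end{lemma}

\begin{proof}
We first show that every kernel satisfies
\begin{equation}\label{full}
[h]\lesssim\int|h|^2\varrho^{-1-\eps}.
\end{equation}
Consider a dyadic piece $R/2\le\varrho\le R$. Where $|\Xi|<R/4$, some
wave has $|q_j|^{z_{a_j}}\ge R/C$, and $\mathbf D(\eps)$ applies. Where
$|\Xi|\ge R/4$, use (\ref{corr}). There $\|g\|^2\le16R^{-2}\|h\|^2$, and
the last three terms of (\ref{corr}) are $\lesssim R^{1-\eps}\|g\|^2$ by
$\mathbf S(\eps)$ and Lemma \ref{l:merge}. This proves (\ref{full}).

Now let $g$ be any kernel supported in $\varrho\le R$. Consider the
splitting of $(a,k)$ into $(b,p),(b',k-p)$. We have
$k^2\le|k|^{z_a}\le R$.

If $b\ne b'$, the new frequency is affine in $p$ with nonzero slope. Put
$\sigma=R^{1-\eps'}$. By (a), the part where $|\Xi|\le\sigma$ costs
$\lesssim\sigma\|g\|^2$. For the rest use (\ref{full}) and
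\[
k^2\int_{|\Xi|>\sigma}|\Xi|^{-1-\eps}\,dp\le CR\sigma^{-\eps}
=CR^{1-\eps'}.
\]

If $b=b'$, we may assume $b\in I_a$, so $b\ne a$. By (a), the part where
$|k|\le R/\delta$ costs $\lesssim R\|g\|^2$. Elsewhere the new frequency
satisfies $|\Xi|\ge\delta|k|$. We use (\ref{full}) and
\[
k^2\int\frac{dp}{(|k|+|p|^{z_b})^{1+\eps}}\le C|k|^{1+1/z_b-\eps}
\le C|k|^{z_a-\eps}\le CR^{1-\eps'}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:D}
$\mathbf D(\eps)$ and $\mathbf S(\eps')$ imply $\mathbf D(\eps')$.
\end{lemma}

\begin{proof}
Cut $h$ according to the types, to the wave which maximizes
$|q_j|^{z_{a_j}+\eps'}$, and to the dyadic size of its wave number. We
may thus assume that the maximizing wave is the last one, $(a,k)$, and
that $R\le|k|\le2R$. We have to prove
\begin{equation}\label{goal}
[h]\lesssim R^{-z_a-\eps'}\|h\|^2.
\end{equation}
If $z_a=2$ or $\lambda\ge R$, this follows from (\ref{F1}). So let
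$\lambda<R$, and choose $b\in I_a$ with $z_a=1+1/z_b$.

By maximality, and because $z_{a_j}(z_a+\eps')\ge z_{a_j}+\eps'$, all
waves satisfy $|q_j|^{z_{a_j}}\le CR$. In particular $|q|\le CR^{1/2}$.
By (\ref{corr1}), every kernel $h'$ supported in $|q|\le CR^{1/2}$,
$|\Xi|\ge\delta R$ satisfies
\begin{equation}\label{off}
[h']\lesssim R^{-3/2}\|h'\|^2\le R^{-z_a}\|h'\|^2 .
\end{equation}
Hence we may assume that $|\Xi|<\delta R$ on the support of $h$.

We now produce the last wave by merging two much shorter waves. Let
$Q=R^{1/z_b}$, which exceeds $4R$ for small $R$. Define a kernel with
one more wave by
\[
g\big(\dots,(b,p),(b,k-p)\big)=
\frac{2\pi\,\mathbf 1_{[Q,2Q]}(p)}{ik\,G^a_{bb}\,Q}\,
h\big(\dots,(a,k)\big).
\]
On its support $\varrho\le CR$, and both new wave numbers have modulus
at least $Q/2$. Since $RQ=R^{z_a}$,
\begin{equation}\label{gnorm}
R\|g\|^2\le CR^{-z_a}\|h\|^2 .
\end{equation}

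The mergers of the two new waves with each other give $h+h'$. Here $h'$
is a combination of copies of $h$ in which the type of the last wave is
changed to some $a'\ne a$. This changes the frequency by
$(c_{a'}-c_a)k$, so (\ref{off}) applies to $h'$. Denoting the sum of all
the other mergers by $A_-'g$, we have
\[
h=Ag-A_+g-i\Xi g-A_-'g-h'.
\]
By (\ref{F2}), $[Ag]\lesssim R\|g\|^2$. By $\mathbf S(\eps')$,
$[A_+g]\lesssim R^{1-\eps'}\|g\|^2$. By Lemma \ref{l:merge}, applied
with $CR$ in place of $R$, the parts of $A_-'g$ which are not slow cost
$\lesssim R\|g\|^2$.

There remain $i\Xi g$ and the slow parts of $A_-'g$. Each of them has
squared norm at most $CR^2\|g\|^2$, and each still contains one of the
two new waves. Applying $\mathbf D(\eps)$ to that wave, we bound their
cost by
\[
R^2Q^{-z_b-\eps}\|g\|^2=R^{1-\eps/z_b}\|g\|^2\le R^{1-\eps'}\|g\|^2 .
\]
Together with (\ref{gnorm}), these estimates give (\ref{goal}).
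\end{proof}

The map $\eps\mapsto\eps'$ sends $1/N$ to $1/(N+1)$. By induction,
$\mathbf D(1/N)$ and $\mathbf S(1/N)$ hold for every $N\ge2$.

\subsection{End of the proof}

Fix a type $a$, a small $k\neq0$ and $\eps=1/N$, and take $\kappa=|k|$.
Let $f$ be a kernel of degree one and type $a$, with $\|f\|=1$,
supported in $|q-k|\le k^2$. Put $X=\sP f=\sJ f$. Then
\[
\langle X,e^{tL}X\rangle=\int|f(q)|^2\,\hS_a(q,t)\,dq ,
\]
which tends to $\hS_a(k,t)$ as the support of $f$ shrinks to $k$. Since
$N$ is arbitrary, powers of $\log\frac1\kappa$ and constant multiples of
$\eps$ in the exponents are harmless.

\begin{proof}[Proof of (\ref{main2})]
If $\xi$ satisfies (\ref{xi}), then $\mathbf D(\eps)$ gives
$\cN(X)\lesssim\kappa^{-z_a-\eps}$. In degree one $\sP=\sJ$, so the
quantity estimated in Lemma \ref{l:gen} does not depend on $\xi$. Hence
(\ref{corr1}) holds in degree one for all real $\xi$. For
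$|\xi|>C_0\kappa$ it applies with $\sigma=\kappa$ and $s=2\kappa$, and
gives $\cN(X)\lesssim\kappa^{-1}$. Shrinking the support of $f$, we
obtain
\[
0\le\re\int_0^\infty e^{-(\lambda+i\xi)t}\,\hS_a(k,t)\,dt
\lesssim\kappa^{-z_a-\eps}
\]
for all $\lambda>0$ and all real $\xi$.

Extend $\hS_a(k,\cdot)$ to negative times by complex conjugation. We
have shown that the Fourier transform of $e^{-\lambda|t|}\hS_a(k,t)$ is
nonnegative and $\lesssim\kappa^{-z_a-\eps}$. Its integral is $2\pi$,
because $\hS_a(k,0)=1$. Plancherel's identity and the limit
$\lambda\to0$ give (\ref{main2}).
\end{proof}

\begin{proof}[Proof of (\ref{main1})]
Let $t>0$, and take $\xi=c_ak$, $\lambda=1/t$ and $h=(L-i\xi)X$. On the
support of $f$ we have $|\Xi|\le C\kappa^2$ and
$\varrho\le C\kappa^{z_a}$. Lemma \ref{l:gen}, (\ref{F1}) and
$\mathbf S(\eps)$ give
\[
\cN(h)\lesssim\kappa^2+[i\Xi f]+[A_+f]\lesssim\kappa^{z_a-2\eps}.
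\]
Write $X_s$ and $h_s$ for the values of $X$ and $h$ along the process.
The difference
\[
e^{-i\xi t}X_t-X_0-\int_0^te^{-i\xi s}h_s\,ds
\]
is a martingale evaluated at time $t$, with variance
$2t\cE(X)\le Ct\kappa^2$. Let $m$ be the spectral measure of the
stationary process $(h_s)$. Then
\[
\E\Big|\int_0^te^{-i\xi s}h_s\,ds\Big|^2
=\int\frac{4\sin^2((y-\xi)t/2)}{(y-\xi)^2}\,m(dy)
\le Ct\int\frac{\lambda\,m(dy)}{\lambda^2+(y-\xi)^2}=Ct\,\cN(h).
\]
Therefore
\[
2-2\re\big(e^{-i\xi t}\langle X,e^{tL}X\rangle\big)
=\E|e^{-i\xi t}X_t-X_0|^2\lesssim t\kappa^{z_a-2\eps}.
\]
Shrinking the support of $f$ gives (\ref{main1}).
\end{proof}

By (\ref{main1}), $|\hS_a(k,t)|\ge\frac12$ for
$t\le|k|^{-z_a+\eps}/(2C)$. This gives the lower bound on the lifetime
and completes the proof of the Theorem.

\begin{proof}[Proof of the Corollary]
For integers $x$ we have $|x|=\int(1-\cos kx)(1-\cos k)^{-1}dk$, with
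the normalized measure. Hence
\[
\sum_x\big|x-\lfloor c_at\rfloor\big|\,S_a(x,t)=
\int\frac{1-\re\big(e^{-ik\lfloor c_at\rfloor}\hS_a(k,t)\big)}
{1-\cos k}\,dk .
\]
For $|w|\le1$ and real $\theta$ we have
$1-\re(e^{i\theta}w)\le2(1-\re w)+\theta^2$. By (\ref{main1}) the
numerator is thus at most $C\min(1,t|k|^{z_a-\eps}+k^2)$. For small
$\eps$ the integral is at most $C(1+t^{1/(z_a-\eps)})$.

The numerator is also at least $1-|\hS_a(k,t)|\ge0$. By (\ref{main2})
and the Schwarz inequality, its average over $[0,T]$ is at least
$\frac12$ for all small $k$ with $|k|\ge CT^{-1/(z_a+\eps)}$. For large
$T$ the averaged integral is therefore at least $T^{1/(z_a+\eps)}/C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} M.~Bal\'azs, T.~Sepp\"al\"ainen: Order of current variance
and diffusivity in the asymmetric simple exclusion process.
\emph{Ann.\ Math.} 171 (2010).

\bibitem{vB} H.~van Beijeren: Exact results for anomalous transport in
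one-dimensional Hamiltonian systems. \emph{Phys.\ Rev.\ Lett.} 108
(2012).

\bibitem{BFS} C.~Bernardin, T.~Funaki, S.~Sethuraman: Derivation of
coupled KPZ-Burgers equation from multi-species zero-range processes.
\emph{Ann.\ Appl.\ Probab.} 31 (2021).

\bibitem{BG} C.~Bernardin, P.~Gon\c calves: Anomalous fluctuations for a
perturbed Hamiltonian system with exponential interactions.
\emph{Commun.\ Math.\ Phys.} 325 (2014).

\bibitem{BGJ} C.~Bernardin, P.~Gon\c calves, M.~Jara: 3/4-fractional
superdiffusion in a system of harmonic oscillators perturbed by a
conservative noise. \emph{Arch.\ Ration.\ Mech.\ Anal.} 220 (2016).

\bibitem{BGJS} C.~Bernardin, P.~Gon\c calves, M.~Jara, M.~Simon:
Nonlinear perturbation of a noisy Hamiltonian lattice field model:
universality persistence. \emph{Commun.\ Math.\ Phys.} 361 (2018).

\bibitem{Bo} J.~Bourgain: Fourier transform restriction phenomena for
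certain lattice subsets and applications to nonlinear evolution
equations. \emph{Geom.\ Funct.\ Anal.} 3 (1993).

\bibitem{CET} G.~Cannizzaro, D.~Erhard, F.~Toninelli: The stationary
AKPZ equation: logarithmic superdiffusivity. \emph{Comm.\ Pure Appl.\
Math.} 76 (2023).

\bibitem{CGMO} G.~Cannizzaro, P.~Gon\c calves, R.~Misturini, A.~Occelli:
From ABC to KPZ. \emph{Probab.\ Theory Relat.\ Fields} 191 (2025).

\bibitem{DM} R.~J.~DiPerna, A.~Majda: The validity of nonlinear
geometric optics for weak solutions of conservation laws.
\emph{Commun.\ Math.\ Phys.} 98 (1985).

\bibitem{FS} P.~L.~Ferrari, H.~Spohn: Scaling limit for the space-time
covariance of the stationary totally asymmetric simple exclusion
process. \emph{Commun.\ Math.\ Phys.} 265 (2006).

\bibitem{GJ} P.~Gon\c calves, M.~Jara: Nonlinear fluctuations of weakly
asymmetric interacting particle systems. \emph{Arch.\ Ration.\ Mech.\
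Anal.} 212 (2014).

\bibitem{JKO} M.~Jara, T.~Komorowski, S.~Olla: Superdiffusion of energy
in a chain of harmonic oscillators with noise. \emph{Commun.\ Math.\
Phys.} 339 (2015).

\bibitem{LQSY} C.~Landim, J.~Quastel, M.~Salmhofer, H.-T.~Yau:
Superdiffusivity of asymmetric exclusion process in dimensions one and
two. \emph{Commun.\ Math.\ Phys.} 244 (2004).

\bibitem{OX} S.~Olla, L.~Xu: Equilibrium fluctuation for an anharmonic
chain with boundary conditions in the Euler scaling limit.
arXiv:1808.00306.

\bibitem{PS} V.~Popkov, M.~Salerno: Hydrodynamic limit of multichain
driven diffusive models. \emph{Phys.\ Rev.\ E} 69 (2004).

\bibitem{PSSS} V.~Popkov, A.~Schadschneider, J.~Schmidt, G.~M.~Sch\"utz:
Fibonacci family of dynamical universality classes. \emph{Proc.\ Natl.\
Acad.\ Sci.\ USA} 112 (2015).

\bibitem{PSS} V.~Popkov, J.~Schmidt, G.~M.~Sch\"utz: Universality
classes in two-component driven diffusive systems. \emph{J.\ Stat.\
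Phys.} 160 (2015).

\bibitem{Sp} H.~Spohn: Nonlinear fluctuating hydrodynamics for
anharmonic chains. \emph{J.\ Stat.\ Phys.} 154 (2014).

\bibitem{SS} H.~Spohn, G.~Stoltz: Nonlinear fluctuating hydrodynamics in
one dimension: the case of two conserved fields. \emph{J.\ Stat.\ Phys.}
160 (2015).

\bibitem{TV} B.~T\'oth, B.~Valk\'o: Onsager relations and Eulerian
hydrodynamic limit for systems with several conservation laws.
\emph{J.\ Stat.\ Phys.} 112 (2003).

\bibitem{V} B.~Valk\'o: Hydrodynamic limit for perturbation of a
hyperbolic equilibrium point in two-component systems. \emph{Ann.\
Inst.\ H.\ Poincar\'e Probab.\ Statist.} 42 (2006).

\bibitem{Y} H.-T.~Yau: $(\log t)^{2/3}$ law of the two dimensional
asymmetric simple exclusion process. \emph{Ann.\ Math.} 159 (2004).

\end{thebibliography}

\end{document}
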